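\documentclass[a4paper,10pt,leqno]{article}
\usepackage[margin=2cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}{Lemma}[section]
\def\R{\mathbb{R}}\def\Z{\mathbb{Z}}\def\T{\mathbb{T}}\def\A{\mathcal{A}}
\let\eps\varepsilon

\title{A scalar reaction--diffusion equation on the four-dimensional torus\\ with no inertial manifold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Mallet-Paret and Sell proved that dissipative scalar reaction--diffusion equations on $\T^d$ have inertial manifolds when $d\le 3$. We show that this fails for every $d\ge4$: for a suitable smooth nonlinearity, the global attractor lies in no finite-dimensional Lipschitz graph. For systems it already fails for $d=3$. As in Chabert's construction of weakly turbulent Schr\"odinger solutions, we move a solution along a chain of Fourier modes with arbitrarily small potentials switched on one after another. Here the potentials are produced by the autonomous equation itself. We also show that the attractor of a scalar equation with analytic nonlinearity is a Lipschitz graph in every dimension.
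\end{abstract}

\section{Introduction}

\subsection{Main result}

We study, on $\T^d=\R^d/(2\pi\Z)^d$, the equation
\begin{equation}\label{main}
\partial_tu=\Delta u+f(x,u),
\end{equation}
where $f$ is smooth and \emph{dissipative}, meaning that $u\cdot f(x,u)<0$ for large $|u|$. Its global attractor $\A$ consists of the values of the solutions which are defined and bounded for all $t\in\R$. It is compact in every Sobolev space $H^\sigma$.

We call a subset of $H^\sigma$ a \emph{Lipschitz graph} if all its points $u,v$ satisfy $\|u-v\|_{H^\sigma}\le C\|P(u-v)\|_{H^\sigma}$ for some constant $C$ and some bounded operator $P$ of finite rank. An \emph{inertial manifold} is an invariant, exponentially attracting Lipschitz graph over a finite-dimensional space. It contains $\A$ and reduces \eqref{main} to a finite system of ODEs.

We write $\|\cdot\|$ for the $L^2$ norm and $\Pi_n$ for the projection on the Fourier modes $\xi$ with $|\xi|^2<n$.

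\begin{theorem}\label{scalar}
Let $d\ge4$. There exist $f\in C^\infty(\T^d\times\R;\R)$, equal to $-u$ for large $|u|$, and points $u_n,v_n\in\A$ such that
\begin{equation}\label{pairs}
0<\|u_n-v_n\|\le\frac1n,\qquad \|\Pi_n(u_n-v_n)\|\le\frac2n\|u_n-v_n\|\qquad(n\ge1).
\end{equation}
Consequently:
\begin{enumerate}
\item[(a)] For any $\sigma\ge0$, no subset of $H^\sigma$ which is locally a Lipschitz graph contains $\A$. In particular \eqref{main} has no inertial manifold, and $\A$ lies in no finite-dimensional $C^1$ submanifold.
\item[(b)] No bi-Lipschitz embedding of $(\A,\|\cdot\|)$ into some $\R^N$ conjugates the flow to that of an ODE with Lipschitz right-hand side.
\end{enumerate}
\end{theorem}

\begin{theorem}\label{system}
The conclusions of Theorem \ref{scalar} hold on $\T^3$ for a system \eqref{main} with $u\in\R^6$.
\end{theorem}

Both dimensions are optimal, by the results recalled below. Smoothness cannot be replaced by analyticity in Theorem \ref{scalar}:

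\begin{theorem}\label{analytic}
Let $d\ge1$ and let $f:\T^d\times\R\to\R$ be dissipative and real-analytic. Then $\|\nabla(u-v)\|\le C\|u-v\|$ for all $u,v\in\A$. Hence $\A$ is a Lipschitz graph in $L^2$.
\end{theorem}

\subsection{Earlier work}

Foias, Sell and Temam \cite{FST} constructed inertial manifolds under a spectral gap condition. This condition covers \eqref{main}, including systems, on $\T^1$ and $\T^2$. On $\T^3$ the gaps are bounded, but Mallet-Paret and Sell \cite{MS} still obtained inertial manifolds for scalar equations with nonlinearity $f(x,u)$, by spatial averaging.

For reaction--diffusion equations, the known negative results concern only \emph{normally hyperbolic} inertial manifolds. Mallet-Paret, Sell and Shao \cite{MSS} excluded them for a scalar equation on the four-dimensional cube, and Romanov \cite{R2} did so for a system in dimension three. These arguments compare the spectra of equilibria and do not exclude a Lipschitz inertial manifold.

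Lipschitz inertial manifolds were excluded by Eden, Kalantarov and Zelik \cite{EKZ} for an abstract parabolic equation with a nonlocal nonlinearity, and by Kostianko and Zelik \cite{KZ} for a system with first-order terms. Both works push the difference of two solutions to ever higher modes along a periodic orbit, and we use the same obstruction. Property (b) is the failure of finite-dimensional limit dynamics in the sense of Romanov \cite{R1}. See \cite{Z} for a survey. To our knowledge the question was open for \eqref{main}, for systems as well as for scalar equations. The scalar equation is a gradient flow, so it has no periodic orbit to work with.

Our method comes from Chabert \cite{Ch}. For the Schr\"odinger equation on $\T^2$, she moves a solution along a chain of Fourier modes by turning on one small potential at a time, and she makes up for its smallness by letting it act for a long time. We borrow three other ideas. Trajectories of infinite length for \eqref{main} were found by Pol\'a\v cik and Rybakowski \cite{PR}. Slow steering along a curve of equilibria is due to Coron and Tr\'elat \cite{CT}. Letting one mode overtake another is classical in counterexamples to unique continuation \cite{Me}.

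Our nonlinearities depend on $x$, and we do not treat $f=f(u)$. Nor do we address the corresponding problem for the Navier--Stokes equations \cite{VN}.

\subsection{Idea of the proof}

The difference of two nearby solutions is governed by $\partial_tw=\Delta w+\partial_uf(x,u)w$. We arrange two families of modes for this equation. The decay rates of one family are fixed. Those of the other go up and down as $u$ travels slowly back and forth through a set of equilibria. If $w$ changes family at each turn, its frequency keeps increasing. Section 2 carries this out for systems, where each change is an explicit rotation.

For a scalar equation the potential $\partial_uf(x,u)$ cannot be prescribed freely, because $u$ keeps returning to the same values. In Section 3 we build a solution which travels back and forth while \emph{increasing in time in a thin slab}. In that slab $u$ acts as a clock, so a time-dependent force can be written as a function of $(x,u)$. In Section 4 we use such forces to change family and to suppress the errors in the more slowly decaying modes.

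For each $n$ this gives a finite chain, produced by an arbitrarily small perturbation of $f$. Different $n$ use different values of the clock, so the perturbations do not interact. We add them up in Section 5.

\section{The chain of modes and the case of systems}

\subsection{The chain}

By the three-square theorem, for each positive $m\equiv1\pmod4$ we may fix $k_m\in\Z^3$ with $|k_m|^2=m$. We shall have modes $A_m$ and $B_m$ of frequency $k_m$, and we shall follow the $2n-1$ arrows
\begin{equation}\label{chain}
A_5\to B_1\to A_9\to B_5\to\dots\to A_{4n+1}\to B_{4n-3}.
\end{equation}
The odd-numbered arrows have the form $A_{m+4}\to B_m$, and the even-numbered ones the form $B_m\to A_{m+8}$. We also set
\[
\ell_n=10^{-n-1},\qquad s_n(q)=1+\ell_n(5+q)\quad(-1\le q\le2).
\]
The functions $s_n$ have disjoint ranges.

\subsection{Construction for Theorem \ref{system}}

Write $u=(s,\beta,w)\in\R\times\R\times\mathbb C^2$ and $f_0(u)=(0,0,(\beta w_1,0))$. Put $A_m=(e^{ik_m\cdot x},0)$ and $B_m=(0,e^{ik_m\cdot x})$. For constant $\beta$, these modes decay at the rates $m-\beta$ and $m$. The two ends of an arrow thus decay at the same rate if $\beta=4$ for an odd arrow, or if $\beta=8$ for an even one.

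Fix $n$ and choose disjoint closed intervals $K_1<\dots<K_{2n-1}$ in $(0,1)$. Take a smooth $\beta_n:[-1,2]\to[4,8]$ with $\beta_n(0)=8$, equal to $4$ on $K_i$ for odd $i$ and to $8$ on $K_i$ for even $i$. Let $\vartheta_i$ be smooth, equal to $0$ on the left of $K_i$ and to $\pi/2$ on its right. If the $i$-th arrow is $X\to Y$, let $J_i(x)$ be the matrix with $J_iX=Y$ and $J_iY=-X$. With $\chi\in C_c^\infty(-1,2)$ equal to $1$ on $[0,1]$, define
\[
g_n(x,u)=\eps_n\,\chi(q)\,q\,\Big(\ell_n,\ \beta_n'(q),\ \sum_i\vartheta_i'(q)J_i(x)w\Big)\qquad\text{if }s=s_n(q),
\]
and $g_n=0$ for other values of $s$. If $\eps_n>0$ tends to zero fast enough, then $f_0+\sum g_n$ is smooth. Let $f$ be smooth, equal to this function for $|u|\le20$ and to $-u$ for large $|u|$.

Set $q=e^{\eps_nt}$ for $t\le0$. Then $(s_n(q),\beta_n(q),w)$ solves \eqref{main} provided that $|w|\le1$ and
\[
\partial_tw=\Delta w+(\beta_n(q)w_1,0)+\sum_i\tfrac{d}{dt}\big(\vartheta_i(q)\big)J_iw .
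\]
Start with a multiple of $A_5$, which tends to $0$ as $t\to-\infty$ because $5-8<0$. While $q\in K_i$, the solution is a nonzero multiple of $X\cos\vartheta_i+Y\sin\vartheta_i$. So $w(0)$ is a nonzero multiple of $B_{4n-3}$.

Since $w$ may be scaled at will, both $(s_n(1),\beta_n(1),0)$ and $(s_n(1),\beta_n(1),hB_{4n-3})$ belong to $\A$ for small $h$. This proves \eqref{pairs}. We deduce (a) and (b) from \eqref{pairs} in Section \ref{conseq}.

\section{Slow solutions of the scalar equation}

It suffices to treat $d=4$, since we may add variables on which nothing depends. From now on points are written $(x,y)\in\T\times\T^3$, with $|x|\le\pi$. Fix $f_0\in C^\infty(\R)$ with
\[
f_0(u)=\tfrac14(u-u^{-3})\ \text{ on }[\tfrac1{10},10],\qquad f_0(u)=-u\ \text{ for }|u|\ge20 .
\]
Sections 3 and 4 prove the following statement.

\begin{proposition}\label{block}
For each $n\ge1$ there is a smooth $g_n(x,y,u)$ with $\|g_n\|_{C^n}\le2^{-n}$, compactly supported in
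\begin{equation}\label{supp}
\{|x|<\ell_n/100,\quad u>0,\quad 3\ell_n<u^2-1<8\ell_n\},
\end{equation}
with the following property. For $f=f_0+g_n$ there exist an equilibrium $e$, a solution $u$ of \eqref{main} on some $(-\infty,T]$, and a solution $w$ of $\partial_tw=\Delta w+\partial_uf(x,y,u)w$, such that
\begin{enumerate}
\item[(i)] $u(t)-e$ and $w(t)$ tend to $0$ exponentially in $L^\infty$ as $t\to-\infty$;
\item[(ii)] $|u^2-1-5\ell_n|\le2\ell_n+14|x|$ everywhere;
\item[(iii)] $w(T)\ne0$ and $\|\Pi_nw(T)\|\le\frac1n\|w(T)\|$.
\end{enumerate}
\end{proposition}

\subsection{An explicit surface of equilibria}

The equation $U''+f_0(U)=0$ is Pinney's equation \cite{Pi}. For $1\le s\le1.1$ and $0\le\beta\le5$, let
\[
\varrho(x)=s\cos^2\tfrac x2+\beta\sin x+\frac{1+\beta^2}{s}\sin^2\tfrac x2 .
\]
Then $\varrho=a+b\cos(x-x_0)$ with $2a=s+(1+\beta^2)/s$ and $a^2-b^2=1$. In particular $\varrho(0)=s$, $\frac1{28}\le\varrho\le28$ and $|\varrho'|\le14$. The function $U=\sqrt\varrho$ satisfies $4U^3U''=2\varrho\varrho''-\varrho'^2=1-U^4$, so it is an equilibrium for $f_0$.

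Let $\mu$ be the lowest eigenvalue of $-\partial_x^2-f_0'(U)$ on $\T$, and let $\varphi>0$ be its eigenfunction. We have $f_0'(U)=\frac14+\frac34\varrho^{-2}$, and the mean of $\varrho^{-2}$ is $a$. Hence
\[
-\max f_0'(U)\le\mu\le-\tfrac14-\tfrac34a .
\]
It follows that $\mu<0$ always, that $\mu>-2$ when $\beta=0$, and that $\mu<-9$ when $\beta=5$.

Fix $n$ and consider the zigzag
\[
s=s_n(q),\qquad\beta=\tfrac52(1+\cos2\pi nq),\qquad-1\le q\le2 .
\]
We write $U(q,x)$, $\mu(q)$ and $\varphi(q,x)$ along it. By continuity there are points $0<q_1<\dots<q_{2n-1}<1$ with
\begin{equation}\label{qi}
\mu(q_i)=-\pi\ \ (i\text{ odd}),\qquad\mu(q_i)=-9\ \ (i\text{ even}).
\end{equation}
The function $Z=\partial_qU$ solves $Z''+f_0'(U)Z=0$. Since $U(q,0)^2=s_n(q)$, we have $Z(q,0)>0$. We may therefore fix an open interval $\omega\ni0$, with $\bar\omega\subset\{|x|<\ell_n/100\}$, such that $Z>0$ on $[-1,2]\times\bar\omega$.

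\subsection{A solution following the zigzag}

Let $\kappa(q)=q/P(q)$, where $P$ is a polynomial which is positive on $[-1,2]$. We choose $P$ in Section \ref{scheme}, and we let $\eps\to0$ last. Constants in $O(\cdot)$ may depend on $n$ and $P$.

\begin{lemma}\label{slow}
For small $\eps>0$ there is a smooth $\bar u(q,x)$ on $[-1,2]\times\T$, with $\bar u=U+O(\eps)$ in every $C^j$, such that
\[
r:=\eps\kappa\,\partial_q\bar u-\partial_x^2\bar u-f_0(\bar u)
\]
vanishes for $x$ outside a fixed compact subset of $\omega$.
\end{lemma}

\begin{proof}
We solve the equation sideways for $0\le x\le2\pi$, by Ovsyannikov's iteration. Let $v_0=0$ and
\[
v_{j+1}(q,x)=\int_0^x(x-x')\big[\eps\kappa\,\partial_q(U+v_j)-f_0(U+v_j)+f_0(U)\big](q,x')\,dx' ,
\]
where $f_0$ stands for $\frac14(u-u^{-3})$. The data are holomorphic in $q$ on a complex $3\rho$-neighbourhood of $[-1,2]$, for some $\rho>0$. Let $d_j(x)$ be the supremum of $|v_{j+1}-v_j|$ on the neighbourhood of radius $\rho(1+(j+1)^{-1/2})$. As long as the iterates remain small, Cauchy's estimate gives
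\[
d_0(x)\le C\eps x^2/2,\qquad d_j(x)\le Cj^{3/2}\int_0^x(x-x')d_{j-1}(x')\,dx' .
\]
Thus $d_j(x)\le\eps C^{j+1}(j!)^{3/2}x^{2j+2}/(2j+2)!$, and the sum of these bounds is $O(\eps)$. So the iterates do remain small, and they converge to some $v=O(\eps)$. Cauchy's estimate and the equation give the same bound for all derivatives of $v$. Finally let $\bar u=U+\chi(x)v$, where $\chi\in C^\infty(\T)$ vanishes near $0$ and equals $1$ outside a compact subset of $\omega$.
\end{proof}

For $x\in\omega$ the map $q\mapsto\bar u(q,x)$ has derivative bounded below. Take $\tilde\chi\in C_c^\infty(-1,2)$ equal to $1$ near $[0,1]$, and define
\[
g^0(x,\bar u(q,x))=\tilde\chi(q)\,r(q,x)\qquad(x\in\omega),
\]
with $g^0=0$ elsewhere. Then $g^0$ is smooth, is supported in \eqref{supp}, and is $O(\eps)$ in every $C^j$.

Let $q(t)$ solve $\dot q=\eps\kappa(q)$ with $q(0)=1$. Then $u^0(t,x)=\bar u(q(t),x)$ solves \eqref{main} with $f=f_0+g^0$ for $t\le0$. As $t\to-\infty$ it tends exponentially to the equilibrium $e=\bar u(0,\cdot)$. The potential $V^0=\partial_u(f_0+g^0)(x,u^0)$ satisfies
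\begin{equation}\label{V0}
V^0=f_0'(U(q(t),x))+O(\eps),\qquad\partial_tV^0=O(\eps).
\end{equation}

\subsection{The two families of modes}

Let $w\neq0$ solve $\partial_tw=-H(t)w$ with $H=-\Delta-V$. Its Rayleigh quotient $R=\langle Hw,w\rangle/\|w\|^2$ satisfies
\begin{equation}\label{ray}
\frac{d}{dt}\log\|w\|=-R,\qquad R'\le-2\,\frac{\|(H-R)w\|^2}{\|w\|^2}+\|\partial_tV\|_{\infty}.
\end{equation}

We need two solutions of $\partial_tw=\partial_x^2w+V^0w$ on $(-\infty,0]\times\T$. The first is
\[
z=\partial_tu^0=\eps\kappa(q)\,(Z+O(\eps)).
\]
The second follows the ground state. The lowest eigenvalue of $-\partial_x^2-V^0(t)$ is $O(\eps)$-Lipschitz in $t$, and it is separated from the other eigenvalues by a fixed gap $G>0$. Start a solution at time $t_0$ from the ground state, and let $\Xi$ be the excess of $R$ over the lowest eigenvalue. By the spectral theorem, $\|(H-R)w\|^2\ge\Xi(G-\Xi)\|w\|^2$. So \eqref{ray} gives $\Xi'\le-G\Xi+O(\eps)$ while $\Xi\le G/2$, and hence $\Xi=O(\eps)$ at all later times. Normalize at $t=0$ and let $t_0\to-\infty$ along a subsequence. We obtain a positive solution $p$ with $\Xi=O(\eps)$ on $(-\infty,0]$.

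We now redefine the modes as
\[
A_m=p(t,x)\,e^{-mt}\cos(k_m\cdot y),\qquad B_m=z(t,x)\,e^{-mt}\cos(k_m\cdot y).
\]
They solve $\partial_tW=\Delta W+V^0W$. Let $\phi_W(q)$ be the normalized multiple of $\varphi\cos(k_m\cdot y)$ if $W=A_m$, and of $Z\cos(k_m\cdot y)$ if $W=B_m$. It is an eigenfunction of $-\Delta-f_0'(U(q,\cdot))$, with eigenvalue $\lambda_W(q)=m+\mu(q)$ or $\lambda_W(q)=m$ respectively. By the above, uniformly in $t\le0$ as $\eps\to0$,
\begin{equation}\label{adiab}
\frac{W}{\|W\|}=\phi_W(q(t))+o(1)\ \text{ in }L^2,\qquad\frac d{dt}\log\|W\|=-\lambda_W(q(t))+o(1).
\end{equation}

If $X\to Y$ is the $i$-th arrow of \eqref{chain}, then $X$ and $Y$ are orthogonal at all times, and \eqref{qi} gives
\begin{equation}\label{gap}
\lambda_X(q_i)-\lambda_Y(q_i)\in\{4-\pi,\,1\}.
\end{equation}
So $Y$ grows relative to $X$ near $q_i$.

\section{Transfer along the chain}

\subsection{Producing a potential with the nonlinearity}

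A \emph{control} is a function $\zeta\in C_c^\infty((t_0,t_0+1)\times\omega\times\T^3)$. We attach to it the speed $\nu=\eps\kappa(q(t_0))$ and the potential
\begin{equation}\label{V}
V=V^0+\frac{(\partial_t-\Delta-V^0)\,\partial_t\zeta}{z/\nu+\partial_t\zeta},
\end{equation}
where the fraction is taken to be zero outside the support of $\zeta$.

\begin{lemma}\label{real}
Take finitely many controls with disjoint time intervals, on which $q_1/2\le q(t)\le1$. Suppose that they are uniformly $O(e^{-c/\eps})$ in every $C^j$, for some $c>0$. Then, for small $\eps$, the function $u=u^0+\sum\nu\zeta$ solves \eqref{main} with $f=f_0+g^0+g^1$, where $g^1$ is smooth, is supported in \eqref{supp}, and tends to $0$ in $C^n$ as $\eps\to0$. Moreover $\partial_uf(x,y,u)$ is given by \eqref{V} during each control, and equals $V^0$ at other times.
\end{lemma}

\begin{proof}
For $x\in\omega$ we have $\partial_tu>0$, and $\partial_tu\ge c'\eps$ during the controls. So $(t,x,y)\mapsto(x,y,u)$ is a diffeomorphism from $(-\infty,0)\times\omega\times\T^3$ onto an open set. During the controls, the derivatives of its inverse are bounded by powers of $1/\eps$. Define
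\[
g^1(x,y,u(t,x,y))=\partial_tu-\Delta u-(f_0+g^0)(x,u)
\]
on this open set, and $g^1=0$ elsewhere. The right-hand side is supported in the supports of the controls and is $O(e^{-c/\eps})$ in $C^n$. This proves the claims on $g^1$.

Differentiating \eqref{main} in time gives $\partial_uf=(\partial_t-\Delta)\partial_tu/\partial_tu$ for $x\in\omega$. Since $\partial_tu=z+\nu\partial_t\zeta$ and $(\partial_t-\Delta-V^0)z=0$, this is \eqref{V}.
\end{proof}

\subsection{The frozen problem}

Fix an arrow $X\to Y$, with index $i$, and freeze the coefficients at $q_i$. Write
\[
V_*=f_0'(U(q_i,\cdot)),\quad H=-\Delta-V_*,\quad Z=Z(q_i,\cdot),\quad\phi=\phi_X(q_i),\quad\lambda=\lambda_X(q_i).
\]
Let $Q$ be the spectral projection of $H$ on the eigenvalues strictly below $\lambda$. It has finite rank.

\begin{lemma}\label{onto}
The following map, defined on $C_c^\infty((0,1)\times\omega\times\T^3)$, is onto the range of $Q$:
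\[
\mathcal L\zeta=Q\int_0^1e^{-(1-t)(H-\lambda)}\Big[\frac\phi Z\,(\partial_t+H)\partial_t\zeta\Big]dt .
\]
\end{lemma}

\begin{proof}
Suppose that $\sum\psi_j$ is orthogonal to the image, where the $\psi_j$ are eigenfunctions with distinct eigenvalues $\lambda_j<\lambda$. Integrating by parts, we find
\[
\partial_t(-\partial_t+H)\sum_je^{(t-1)(\lambda_j-\lambda)}\,\frac{\phi\psi_j}Z=0\quad\text{on }(0,1)\times\omega\times\T^3 .
\]
The exponents are distinct and nonzero. So $(H-\lambda_j+\lambda)(\phi\psi_j/Z)=0$ on $\omega\times\T^3$ for each $j$.

Put $v=\phi/Z$, $\tilde v=\psi_j/Z$ and $M=Z^{-1}HZ=-\Delta-2(Z'/Z)\partial_x$. Then $Mv=\lambda v$, $M\tilde v=\lambda_j\tilde v$ and $M(v\tilde v)=(\lambda_j-\lambda)v\tilde v$. By Leibniz's rule,
\begin{equation}\label{transport}
\nabla v\cdot\nabla\tilde v=\lambda\,v\tilde v .
\end{equation}
The function $Z$ changes sign, because it is orthogonal to $\varphi$. Let $I\supset\omega$ be the maximal interval on which $Z>0$. All functions involved are real-analytic, so \eqref{transport} holds on $I\times\T^3$.

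Write $v=\alpha(x)\cos(k\cdot y)$ and $\lambda=|k|^2-\gamma$, where $k\ne0$. There are two cases.
\begin{itemize}
\item If $X$ is a $B$-mode, then $\gamma=0$ and $\alpha$ is constant. Let $x_*$ be any point of $I$.
\item If $X$ is an $A$-mode, then $\gamma=\pi$ and $\alpha$ is a positive multiple of $\varphi/Z$. It tends to $+\infty$ at both ends of $I$. Let $x_*$ be a minimum point.
\end{itemize}
In both cases $\alpha'(x_*)=0$, and $M\alpha=-\gamma\alpha$ gives $\alpha''(x_*)=\gamma\alpha(x_*)$. Use orthonormal coordinates in $y$, the first being $y_1=k\cdot y/|k|$. Near $(x_*,0)$,
\[
v^{-1}\nabla v\cdot\nabla=\gamma(x-x_*)\partial_x-|k|^2y_1\partial_{y_1}+(\text{a vector field vanishing to second order}).
\]
Suppose $\tilde v\not\equiv0$. Take a monomial of lowest total degree in its Taylor series at $(x_*,0)$, of degree $a$ in $x-x_*$ and $b$ in $y_1$. Then \eqref{transport} gives $\gamma a-|k|^2b=|k|^2-\gamma$, that is,
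\[
\gamma\,(a+1)=|k|^2(b+1).
\]
The right-hand side is a positive integer, so this is impossible for $\gamma=0$ and for $\gamma=\pi$. Hence every $\psi_j$ vanishes.
\end{proof}

\subsection{First move: suppressing the slower modes}

\begin{lemma}\label{step}
There exist $\tau\ge1$, $\delta\in(0,1)$ and constants $C_j$, independent of $P$ and $\eps$, with the following property. Assume that
\[
|V^0-V_*|\le\delta\quad\text{and}\quad|z/\nu-Z|\le\delta\qquad\text{on }[t_0,t_0+\tau].
\]
Let $W$ solve $\partial_tW=\Delta W+V^0W$, with $W(t_0)/\|W(t_0)\|$ within $\delta$ of $\pm\phi$ in $L^2$. Let $\|w(t_0)-W(t_0)\|\le\eta\|W(t_0)\|$, where $\eta\le\delta$. Then there is a control with $\|\zeta\|_{C^j}\le C_j\eta$ for which the solution of $\partial_tw=\Delta w+Vw$ satisfies
\[
\|w-W\|\le e^{\tau/4}\,\eta\,\|W\|\qquad\text{at time }t_0+\tau .
\]
\end{lemma}

\begin{proof}
We may assume that $t_0=0$, $\|W(0)\|=1$ and $\|W(0)-\phi\|\le\delta$. The function $r=e^{\lambda t}(w-W)$ solves
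\[
\partial_tr=-(H-\lambda)r+(V^0-V_*)r+(V-V^0)e^{\lambda t}w .
\]
Fix a linear right inverse of $\mathcal L$, and use it to choose $\zeta$ with $\mathcal L\zeta=-Qe^{-(H-\lambda)}r(0)$. Then $\|\zeta\|_{C^j}\le C_j\eta$.

By \eqref{V}, $V-V^0=Z^{-1}(\partial_t+H)\partial_t\zeta+O(\delta\eta)$ in $L^\infty$. By Gronwall's lemma, $e^{\lambda t}W$ and $e^{\lambda t}w$ are both $\phi+O_\tau(\delta)$ in $L^2$ on $[0,\tau]$. Therefore $r=r_*+O_\tau(\delta\eta)$ in $L^2$, where
\[
\partial_tr_*=-(H-\lambda)r_*+\frac\phi Z(\partial_t+H)\partial_t\zeta,\qquad r_*(0)=r(0).
\]
These constants do not depend on $P$ or $\eps$. Our choice of $\zeta$ gives $Qr_*(1)=0$. Since $H\ge\lambda$ on the kernel of $Q$, we get $\|r_*(\tau)\|\le\|r_*(1)\|\le C\eta$, with $C$ independent of $\tau$. Choose $\tau$ with $e^{\tau/4}\ge2C$, and then choose $\delta$ small.
\end{proof}

\subsection{Second move: changing mode}

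For each arrow, fix a closed interval $K_i\subset(q_1/2,1)$ around $q_i$. We take these intervals disjoint and so short that, for $q\in K_i$:
\begin{itemize}
\item $f_0'(U(q,\cdot))$ and $Z(q,\cdot)$ are uniformly within $\delta/2$ of their values at $q_i$;
\item $\|\phi_X(q)-\phi\|\le\delta/4$;
\item $\lambda_X(q)-\lambda_Y(q)\ge4/5$, which is possible by \eqref{gap}.
\end{itemize}
The $K_i$ do not depend on $P$. By \eqref{V0} and \eqref{adiab}, for small $\eps$ and while $q(t)\in K_i$, the assumptions of Lemma \ref{step} on $V^0$ and $z$ hold, and
\begin{equation}\label{inK}
\Big\|\frac X{\|X\|}-\phi\Big\|\le\frac\delta2,\qquad\frac d{dt}\log\frac{\|Y\|}{\|X\|}\ge\frac34 .
\end{equation}

Let $\Lambda=\max f_0'(U)+4n+3$ and $\theta=1/(10\Lambda)$. Let $W$ be a mode of the chain, or a combination of the two ends of an arrow. When no control acts, \eqref{adiab} gives
\begin{equation}\label{free}
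\frac{\|w-W\|}{\|W\|}(t+t')\le e^{\Lambda t'}\,\frac{\|w-W\|}{\|W\|}(t)\qquad(t'\ge0).
\end{equation}
We say that $w$ \emph{follows $W$ with error $\eta$} at a given time if $\|w-cW\|\le\eta\|cW\|$ for some $c\neq0$.

\begin{lemma}\label{switch}
Let $D=\eps^{-1}\int_{K_i}dq/\kappa$ be the time spent by $q(t)$ in $K_i$. Suppose that $w$ follows $X$ with error $e^{-D}$ when $q(t)$ enters $K_i$. If $\eps$ is small, there are controls, with disjoint time intervals in this period and of size $O(e^{-D/3})$ in every $C^j$, such that $w$ follows $Y$ with error $e^{-\theta D/2}$ when $q(t)$ leaves $K_i$.
\end{lemma}

\begin{proof}
Count time from the entrance, and replace $X$ by a multiple so that $c=1$. Let $t_1$ be the largest multiple of $\tau$ not exceeding $(1-\theta)D$. Scale $Y$ so that $\|Y(t_1)\|=\frac\delta4\|X(t_1)\|$, and put $W=X+Y$.

By \eqref{inK} and orthogonality, $W/\|W\|$ stays within $\delta$ of $\pm\phi$ on $[0,t_1]$. Moreover $\|Y(0)\|\le\frac14e^{-3t_1/4}\|X(0)\|$, so
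\[
\|w(0)-W(0)\|\le e^{-3t_1/4}\|W(0)\| .
\]
Apply Lemma \ref{step} on the $t_1/\tau$ consecutive intervals of length $\tau$. The relative error at their endpoints never exceeds $e^{-3t_1/4+t_1/4}=e^{-t_1/2}$, which is less than $\delta$. The controls therefore have the stated size.

On $[t_1,D]$ we use no control. We have $\theta D\le D-t_1\le\theta D+\tau$. At time $D$, \eqref{free} and \eqref{inK} give
\[
\|w-W\|\le e^{-t_1/2+\Lambda(\theta D+\tau)}\|W\|\le Ce^{-0.35D}\|W\|,\qquad\|X\|\le Ce^{-3\theta D/4}\|Y\| .
\]
Hence $\|w-Y\|\le e^{-\theta D/2}\|Y\|$ for large $D$.
\end{proof}

\subsection{Choice of the speed and proof of Proposition \ref{block}}\label{scheme}

Let $L_i=\int_{K_i}dq/\kappa$, and let $L'$ be the integral of $1/\kappa$ over the gaps between consecutive intervals $K_i$. We choose $P$ so that
\begin{equation}\label{L}
\theta L_i/2>L_{i+1}+\Lambda L'\qquad(1\le i<2n-1).
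\end{equation}
These inequalities hold for a step function equal to $1$ outside the $K_i$, if its values on the $K_i$ are chosen large enough, from the last interval to the first. They persist when this function is approximated in $L^1$ by a polynomial which is positive on $[-1,2]$.

Let $w=A_5$ until $q(t)$ enters $K_1$, and apply Lemma \ref{switch} to each arrow in turn. On leaving $K_i$ the error is $e^{-\theta L_i/(2\eps)}$. By \eqref{free} and \eqref{L}, it is at most $e^{-L_{i+1}/\eps}$ on entering $K_{i+1}$. So the induction continues.

Let $T$ be the time at which $q(t)$ leaves $K_{2n-1}$. At that time $w$ follows $B_{4n-3}$ with an error which tends to $0$ with $\eps$. Since $\Pi_nB_{4n-3}=0$, property (iii) holds for small $\eps$.

Lemma \ref{real} provides $u$ and $g_n=g^0+g^1$, with $\|g_n\|_{C^n}\le2^{-n}$ for small $\eps$. Property (ii) follows from $u=U+O(\eps)$ and $|U^2-s_n(q)|\le14|x|$ for $0\le q\le1$. Finally $\lambda_{A_5}(0)=5+\mu(0)<-4$. So \eqref{adiab} shows that $w$ decays exponentially in $L^2$ as $t\to-\infty$, hence in $L^\infty$ by parabolic smoothing. This gives (i). \qed

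\section{Conclusion}

\subsection{Adding the perturbations}

Set $f=f_0+\sum_{n\ge1}g_n$. It is smooth and equals $-u$ for $|u|\ge20$. Let $e,u,w$ be given by Proposition \ref{block} for some $n$, and let $n'\ne n$. At points where $|x|<\ell_{n'}/100$, property (ii) gives
\[
u^2-1\ge3\ell_n-0.14\ell_{n'}>8\ell_{n'}\ \ \text{if }n'>n,\qquad u^2-1\le7\ell_n+0.14\ell_{n'}<3\ell_{n'}\ \ \text{if }n'<n .
\]
Thus the graphs of $u$ and $e$ avoid the support of $g_{n'}$. So $e$, $u$ and $w$ solve the same equations with the full nonlinearity $f$.

\subsection{Pairs of points of the attractor}

We show that $w(T)$ is tangent to $\A$. Choose $\gamma>0$ smaller than the decay rates in (i), and not an eigenvalue of $\Delta+\partial_uf(e)$. For $t_0\le T$, let $E$ be the space of continuous functions on $(-\infty,t_0]\times\T^4$ with finite norm $\sup e^{-\gamma(t-t_0)}|v|$.

The operator $\partial_t-\Delta-\partial_uf(e)$ has a right inverse $\mathcal G$ on $E$, bounded independently of $t_0$. Indeed, one integrates from $t_0$ on the finitely many eigenvalues above $\gamma$, and from $-\infty$ on the rest of the spectrum. The function $u^h=u+hw+v$ solves \eqref{main} if
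\[
v=\mathcal G\big[f(u+hw+v)-f(u)-h\,\partial_uf(u)w-\partial_uf(e)v\big].
\]
The bracket equals $(\partial_uf(u)-\partial_uf(e))v+O(|hw+v|^2)$. For $t_0$ sufficiently negative and $h$ small, the contraction principle gives a solution $v=O(h^2)$ in $E$.

Continue $u$ and $u^h$ forward in time. They remain bounded by the maximum principle, so $u(T)$ and $u^h(T)$ belong to $\A$. Moreover
\[
u^h(T)-u(T)=hw(T)+O(h^2).
\]
By (iii), the points $u_n=u^h(T)$ and $v_n=u(T)$ satisfy \eqref{pairs} for small $h\neq0$.

\subsection{Consequences}\label{conseq}

The following argument applies to scalar equations and to systems. Let $d_n=u_n-v_n$.

By \eqref{pairs}, $d_n/\|d_n\|_{H^\sigma}$ tends weakly to $0$ in $H^\sigma$. Hence $\|Pd_n\|_{H^\sigma}/\|d_n\|_{H^\sigma}\to0$ for every bounded $P$ of finite rank. By compactness, $u_n$ and $v_n$ converge in $H^\sigma$ to a common point of $\A$ along a subsequence. So no neighbourhood of that point in $\A$ is a Lipschitz graph. This proves (a).

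Let $d_n(t)$ be the difference of the solutions starting from $u_n$ and $v_n$. Duhamel's formula gives
\[
\|d_n(t)\|\le\|e^{t\Delta}d_n\|+C\int_0^t\|d_n(t')\|\,dt' .
\]
For each $t>0$ we have $\|e^{t\Delta}d_n\|/\|d_n\|\to0$. By Gronwall's lemma and dominated convergence, $\|d_n(1)\|/\|d_n\|\to0$. A bi-Lipschitz conjugacy with a Lipschitz ODE would bound this ratio from below. This proves (b), and completes the proofs of Theorems \ref{scalar} and \ref{system}.

\subsection{Analytic nonlinearities}

The trajectories built above have lengths tending to infinity. We prove Theorem \ref{analytic} by showing that this is necessary, and that analyticity forbids it.

Equation \eqref{main} is the $L^2$ gradient flow of an energy $\mathcal E$. We use the \L ojasiewicz--Simon inequality \cite[Theorem 3]{Si}: for analytic $f$, each equilibrium $e$ has a $C^{2,\alpha}$ neighbourhood on which
\[
|\mathcal E(u)-\mathcal E(e)|^{1-\theta}\le C\|\Delta u+f(x,u)\|
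\]
for some $\theta\in(0,\frac12]$ and some $C$. Cover the equilibria by finitely many such neighbourhoods. On the rest of $\A$, $\|\partial_tu\|$ is bounded below. So there are a finite set $S\subset\R$ and constants $\theta,C$ such that $\operatorname{dist}(\mathcal E(u),S)^{1-\theta}\le C\|\partial_tu\|$ on all of $\A$. Since $\frac d{dt}\mathcal E=-\|\partial_tu\|^2$, every trajectory in $\A$ satisfies
\[
\int_\R\|\partial_tu\|\,dt\le C\int_{\min_\A\mathcal E}^{\max_\A\mathcal E}\operatorname{dist}(c,S)^{\theta-1}\,dc<\infty .
\]
Parabolic smoothing gives $\|\partial_tu(t+1)\|_\infty\le C\|\partial_tu(t)\|$. Hence $\int_\R\|\partial_tu\|_\infty\,dt$ is also bounded uniformly.

Let $u,v$ be trajectories in $\A$ with $u(0)\ne v(0)$. Then $w=u-v$ is nonzero for $t\le0$, and it solves $\partial_tw=\Delta w+Vw$ with $V=\int_0^1\partial_uf(x,v+\sigma w)\,d\sigma$. Both $\|V\|_\infty$ and $\int\|\partial_tV\|_\infty\,dt$ are bounded independently of $u$ and $v$.

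Since $w$ is bounded, the first identity in \eqref{ray} forces $\liminf_{t\to-\infty}R\le0$. The second relation in \eqref{ray} then gives $R(0)\le C$. Therefore $\|\nabla w(0)\|\le C\|w(0)\|$, and so $\|w(0)\|\le2\|\Pi_Nw(0)\|$ for a fixed large $N$. \qed

\begin{thebibliography}{99}
\bibitem{Ch} A. Chabert, Weakly turbulent solution to the Schr\"odinger equation on the two-dimensional torus with real potential decaying to zero at infinity, \emph{Anal. PDE} 18 (2025), 2061--2080.
\bibitem{CT} J.-M. Coron, E. Tr\'elat, Global steady-state controllability of one-dimensional semilinear heat equations, \emph{SIAM J. Control Optim.} 43 (2004).
\bibitem{EKZ} A. Eden, V. Kalantarov, S. Zelik, Counterexamples to regularity of Ma\~n\'e projections in the theory of attractors, \emph{Russian Math. Surveys} 68 (2013).
\bibitem{FST} C. Foias, G. Sell, R. Temam, Inertial manifolds for nonlinear evolutionary equations, \emph{J. Differential Equations} 73 (1988).
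\bibitem{KZ} A. Kostianko, S. Zelik, Inertial manifolds for 1D reaction-diffusion-advection systems. Part II: periodic boundary conditions, \emph{Commun. Pure Appl. Anal.} 17 (2018).
\bibitem{MS} J. Mallet-Paret, G. Sell, Inertial manifolds for reaction diffusion equations in higher space dimensions, \emph{J. Amer. Math. Soc.} 1 (1988).
\bibitem{MSS} J. Mallet-Paret, G. Sell, Z. Shao, Obstructions to the existence of normally hyperbolic inertial manifolds, \emph{Indiana Univ. Math. J.} 42 (1993).
\bibitem{Me} V. Z. Meshkov, On the possible rate of decay at infinity of solutions of second order partial differential equations, \emph{Math. USSR-Sb.} 72 (1992).
\bibitem{Pi} E. Pinney, The nonlinear differential equation $y''+p(x)y+cy^{-3}=0$, \emph{Proc. Amer. Math. Soc.} 1 (1950).
\bibitem{PR} P. Pol\'a\v cik, K. Rybakowski, Nonconvergent bounded trajectories in semilinear heat equations, \emph{J. Differential Equations} 124 (1996).
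\bibitem{R1} A. V. Romanov, Finite-dimensional limiting dynamics for dissipative parabolic equations, \emph{Sb. Math.} 191 (2000).
\bibitem{R2} A. V. Romanov, On the hyperbolicity properties of inertial manifolds of reaction--diffusion equations, \emph{Dyn. Partial Differ. Equ.} 13 (2016).
\bibitem{Si} L. Simon, Asymptotics for a class of non-linear evolution equations, with applications to geometric problems, \emph{Ann. of Math.} 118 (1983).
\bibitem{VN} T. N. H. Vu, T. H. Nguyen, Periodicity and inertial manifolds for Navier--Stokes flows on $d$-spheres, arXiv:2610.11084.
\bibitem{Z} S. Zelik, Inertial manifolds and finite-dimensional reduction for dissipative PDEs, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 144 (2014).
\end{thebibliography}

\end{document}
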